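# Finite 2-class field towers of rank four: a negative answer to Martinet's question

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Golod–Shafarevich, an imaginary quadratic field whose class group has 2-rank at least 5 has an infinite 2-class field tower. In 1978 Martinet asked whether the same holds for 2-rank 4. We show that it does not. For a positive proportion of the fields of 2-rank 4, including $\mathbb Q(\sqrt{-18354})$, the tower is finite of length exactly 3. We determine its degree up to a bounded factor. Using recent results on the Fontaine–Mazur conjecture, we also prove a general finiteness criterion, which covers $\mathbb Q(\sqrt{-1785})$ and $\mathbb Q(\sqrt{-2310})$.

## 1. Introduction

Let $K=K^0\subset K^1\subset K^2\subset\cdots$ be the Hilbert 2-class field tower of a quadratic field $K$, and let $K^\infty$ be its union. Write the discriminant as a product $d_1\cdots d_t$ of prime discriminants, and let $p_i$ be the prime dividing $d_i$. If $K$ is imaginary, its 2-class group $\mathrm{Cl}_2(K)$ has rank $t-1$. Using Kronecker symbols, put
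$$S_i=\{\,j\ne i:\ (d_j/p_i)=-1\,\}.$$
These sets encode the Rédei matrix of $K$.

Ahlqvist and Carlson [AC], extending [CS], computed the cup products in the étale cohomology of $\operatorname{Spec}\mathcal O_K$. The cup products of degree-one classes modulo 2 give the quadratic terms of the relations of $\mathrm{Gal}(K^\infty/K)$. For quadratic fields they are governed by the sets $S_i$ and the signs of the $d_i$. We show that this quadratic information can force the tower to terminate in the borderline case of the Golod–Shafarevich theorem.

### Previous results

Let $K$ be imaginary. The tower is infinite if the 2-rank is at least 5, by [GS] with the refinement of Gaschütz and Vinberg. Finite towers are known in rank at most 3; see for example [BLS, No].

Martinet [Ma] asked whether the tower is always infinite in rank 4. The affirmative answer is often called *Martinet's conjecture*. It has been proved in the following cases:

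- the 4-rank is at least 3 (Hajir [Ha], improving a result of Koch);
- exactly one $d_i$ is negative (Mouhib [Mo]);
- many further cases described by Rédei matrices (Benjamin [Be], Sueyoshi [Su], Wang [Wa]).

To my knowledge, no imaginary quadratic field of 2-rank 4 has been proved to have a finite tower. The closest result is the computational evidence of Boston and Wang [BW] for discriminant $-5460$.

### New results

**Theorem A.** *Let $d_i$, $i\in\mathbb Z/5$, be pairwise coprime negative prime discriminants such that*
$$S_i=\{i+1,\ i+2\}\qquad\text{for all } i. \tag{I}$$
*Let $K=\mathbb Q(\sqrt{d_0d_1d_2d_3d_4})$.*

1. *We have $\mathrm{Cl}_2(K)\cong(\mathbb Z/2)^4$, and the 2-class field tower of $K$ is finite of length exactly 3.*
2. *If $h_i$ is the 2-part of the class number of $\mathbb Q(\sqrt{d_id_{i+1}d_{i+2}})$, then*
$$[K^2:K^1]=2h_0h_1h_2h_3h_4,\qquad 2\le [K^3:K^2]\le 2^{10}.$$
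3. *Let $d$ be a sixth negative prime discriminant with $(d/p_i)=1$ for all $i$. Then the real quadratic field $\mathbb Q(\sqrt{d\,d_0\cdots d_4})$ has 2-class rank 4 and a finite 2-class field tower of length at most 3.*

Thus Martinet's conjecture is false, and the Golod–Shafarevich threshold 5 is best possible. Condition (I) holds for a proportion $3/2048$ of all imaginary quadratic fields of 2-rank 4, ordered by discriminant (§6).

**Example.** The tuple $(-8,-3,-19,-7,-23)$ satisfies (I) and gives $K=\mathbb Q(\sqrt{-18354})$. The discriminants $-456,-399,-3059,-1288,-552$ have class numbers $8,16,24,8,8$. Hence $[K^2:K]=2^{21}$ and $[K^\infty:K]\le 2^{31}$.

For the second theorem, let $K$ be any imaginary quadratic field. Let $\mathfrak r$ be the graded Lie algebra over $\mathbb F_2$ with generators $\xi_1,\dots,\xi_t$ and relations
$$(\operatorname{ad}\xi_i)^2=0,\qquad \sum_{j\in S_i}[\xi_i,\xi_j]=0\qquad(1\le i\le t).$$
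Put $\gamma=\sum_{d_i<0}\xi_i$.

**Theorem B.** *If $\mathfrak r$ is finite-dimensional and $[\mathfrak r,\gamma]$ has codimension at most 1 in $[\mathfrak r,\mathfrak r]$, then the 2-class field tower of $K$ is finite. These hypotheses hold if $t=5$, the negative prime discriminants are $d_1,d_2,d_3$, and the sets $S_i$ are given by one of the following rows.*

| Type | $S_1$ | $S_2$ | $S_3$ | $S_4$ | $S_5$ |
|---|---|---|---|---|---|
| II | 2,4 | 3,4,5 | 1,5 | 1,2,5 | 2,3,4 |
| III | 2,4,5 | 3,4,5 | 1,5 | 1,2,5 | 1,2,3,4 |
| IV | 2,3,4,5 | 3,4 | 4,5 | 1,2,3,5 | 1,3,4 |
| V | 2,4 | 1,3,4,5 | 1,4,5 | 2,3,5 | 2,3,4 |

The tuple $(-11,-3,-7,8,5)$ has type II and gives $\mathbb Q(\sqrt{-2310})$. The tuple $(-4,-3,-7,5,17)$ has type V and gives discriminant $-7140$, the second smallest of 2-rank 4. Theorem B raises the proportion above to $3/128$. The smallest discriminant, $-5460$, is not settled here.

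**What the proofs depend on.** Theorem A uses only classical results. Theorem B also uses the following case of the Fontaine–Mazur conjecture.

> **(FM)** Let $E/\mathbb Q_2$ be finite. Let $\rho:G_{\mathbb Q}\to \mathrm{GL}_2(E)$ be continuous, odd, absolutely irreducible and ramified at finitely many primes. If inertia at 2 has finite image, then $\rho$ has finite image.

This follows by combining three results.

- By [OA, Theorem 1.1], every continuous, odd, absolutely irreducible, finitely ramified $\rho:G_{\mathbb Q}\to\mathrm{GL}_2(E)$ is pro-modular, that is, comes from a completed Hecke algebra.
- By [Pa, Theorem 1.0.4], an irreducible pro-modular representation that is Hodge–Tate of weights $0,0$ comes from a classical eigenform of weight one.
- By [DS], the representation of such a form has finite image.

The reference [OA] is a recent preprint, whose proof I have not checked. Theorem A is independent of it.

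**Method and credit.** Following Fröhlich and Koch [Ko], we work with $\mathrm{Gal}(K^\infty/\mathbb Q)$ and its inertia generators. The new observation is that under (I) the quadratic relations define a nilpotent Lie algebra. Complex conjugation then forces the group to be virtually abelian.

Automorphisms with few fixed points were used on analytic Galois groups by Boston [Bo] and by Hajir and Maire. The strategy of deducing finiteness from Fontaine–Mazur appears in [Pi, AP, Lu] for two-generator tower groups at odd primes.

## 2. Preliminaries

Subgroups are closed and generation is topological. We write $g^h=h^{-1}gh$ and $[g,h]=g^{-1}g^h$. For a group $H$, the subgroup generated by $m$-th powers is $H^m$. We repeatedly use the following fact:
$$\text{if } x^2=1,\text{ then conjugation by } x \text{ inverts } [g,x]\text{ for every } g. \tag{1}$$

### The Galois group over $\mathbb Q$

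**Lemma 1.** *Let $K$ be a quadratic field, $\Gamma=\mathrm{Gal}(K^\infty/\mathbb Q)$ and $N=[\Gamma,\Gamma]$.*

1. *The pro-2 group $\Gamma$ is generated by involutions $x_i$, where $x_i$ generates an inertia group above $p_i$.*
2. *Each $x_i$ commutes with an element $y_i\equiv\prod_{j\in S_i}x_j \pmod N$.*
3. *Complex conjugation is congruent to $\prod_{d_i<0}x_i$ modulo $N$.*
4. *Every open subgroup of $\Gamma$ has finite abelianization.*

*Proof.* Since $K^\infty/K$ is unramified, the inertia groups above $p_i$ have order 2, and those at other finite primes are trivial. A maximal open subgroup containing all the $x_i$ would define a quadratic field unramified at every finite prime. This proves part 1.

By genus theory, the fixed field of $N$ is $\mathbb Q(\sqrt{d_1},\dots,\sqrt{d_t})$ if $K$ is imaginary. It is the maximal real subfield of this field if $K$ is real. On it, $x_j$ is induced by changing the sign of $\sqrt{d_j}$ alone. This gives part 3.

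The decomposition group containing $\langle x_i\rangle$ normalizes this group of order 2, and therefore centralizes it. For $y_i$, take a Frobenius element, multiplied by $x_i$ if necessary. This gives part 2.

Part 4 follows from the finiteness of class numbers. ∎

### The Zassenhaus filtration

Let $\Gamma$ be a pro-2 group generated by finitely many elements of order at most 2. Let $D_n$ be its Zassenhaus filtration [DDMS, Chapters 11–12]. Then
$$D_1=\Gamma,\qquad D_2=[\Gamma,\Gamma],\qquad [D_m,D_n]\subset D_{m+n},\qquad D_n^2\subset D_{2n}.$$
Put $L_n=D_n/D_{n+1}$. Commutators and squares make $L=\bigoplus L_n$ a restricted Lie algebra over $\mathbb F_2$, generated by $L_1$. In it,
$$(u+v)^{[2]}=u^{[2]}+v^{[2]}+[u,v],\qquad \operatorname{ad}(u^{[2]})=(\operatorname{ad}u)^2 .$$
We use two standard consequences.

**(Z1)** If a set of homogeneous elements spans the ordinary Lie subalgebra generated by $L_1$, then these elements and their iterated squares span $L$.

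**(Z2)** A subset of $D_n$ generates $D_n$ if the classes of its elements and of their iterated squares span $L_m$ for all $m\ge n$.

## 3. A theorem on pro-2 groups

**Theorem 2.** *Let $\Gamma$ be a pro-2 group generated by elements $x_i$, $i\in\mathbb Z/5$, with $x_i^2=1$. Put $N=[\Gamma,\Gamma]$ and $P=[N,N]$. Suppose that:*

- *each $x_i$ commutes with an element $y_i\equiv x_{i+1}x_{i+2}\pmod N$;*
- *there is an element $c\equiv x_0x_1x_2x_3x_4\pmod N$ with $c^2=1$.*

*Then $\Gamma$ has an abelian normal subgroup of index at most $2^{16}$. Moreover, $P$ is central in $N$ and has order at most $2^{10}$.*

*Proof.* Put $e_i=[x_i,x_{i+1}]$. Let $\xi_i\in L_1$ and $\varepsilon_i\in L_2$ be the classes of $x_i$ and $e_i$.

**Step 1: the Lie algebra.** We have $\xi_i^{[2]}=0$, and the relation $[x_i,y_i]=1$ gives
$$\varepsilon_i=[\xi_i,\xi_{i+1}]=[\xi_i,\xi_{i+2}].$$
Every pair of indices has the form $\{i,i+1\}$ or $\{i,i+2\}$. So the $\varepsilon_i$ span $L_2$.

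Since $(\operatorname{ad}\xi_j)^2=0$, we have $[\varepsilon_i,\xi_j]=0$ for $j=i,i+1,i+2$. The element $y_{i-1}^2$ commutes with $x_{i-1}$, and its class is $(\xi_i+\xi_{i+1})^{[2]}=\varepsilon_i$. Hence also $[\varepsilon_i,\xi_{i-1}]=0$.

The Jacobi identity for $\xi_i,\xi_{i+1},\xi_{i+3}$ reads
$$[\varepsilon_i,\xi_{i+3}]+[\varepsilon_{i+1},\xi_i]+[\varepsilon_{i+3},\xi_{i+6}]=0. \tag{2}$$
Its middle term vanishes. Therefore $\alpha=[\varepsilon_i,\xi_{i+3}]$ is independent of $i$. In particular $\alpha$ lies in the image of every $\operatorname{ad}\xi_j$, so it commutes with every $\xi_j$.

Thus the $\xi_i$, the $\varepsilon_i$ and $\alpha$ span the Lie algebra generated by $L_1$. By (Z1), $L_n=0$ unless $n$ has the form $2^k$ or $3\cdot2^k$. In particular
$$D_5=D_6,\qquad D_7=D_8,\qquad [D_3,\Gamma]\subset D_5 .$$
The three subgroups lemma gives $P\subset[[N,\Gamma],\Gamma]\subset D_6$.

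**Step 2: computing modulo $D_6$.** In $\Gamma/D_6$, the subgroup $N/D_6$ is abelian, and $A=D_3/D_6$ is central and elementary abelian. Write $A$ additively. The commutator induces a bilinear map
$$\beta:L_2\times L_1\to A.$$
Squaring induces a well-defined map $L_2\to A$. Let $s_i$ be the image of $\varepsilon_i$ under it.

The class $\varepsilon_i$ has three useful representatives:

- $e_i$, which is inverted by $x_i$ and $x_{i+1}$;
- $[x_i,x_{i+2}]$, which is inverted by $x_{i+2}$;
- $y_{i-1}^2$, which commutes with $x_{i-1}$.

Hence
$$\beta(\varepsilon_i,\xi_j)=s_i\quad(j=i,i+1,i+2),\qquad \beta(\varepsilon_i,\xi_{i-1})=0. \tag{3}$$
The group $\Gamma/D_6$ has nilpotency class at most 3, so the Hall–Witt identity gives the analogue of (2) for $\beta$. Therefore
$$a=\beta(\varepsilon_i,\xi_{i+3})\in A \tag{4}$$
is independent of $i$. Its image in $L_3$ is $\alpha$.

Summing (3) and (4) over $j$ shows that $[e_i,c]$ has class $s_i+a$ in $A$. Consequently each of the elements
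$$b_i=(e_ic)^2=e_i^2[e_i,c]$$
represents $a$. We record that
$$e_i^c=e_i^{-1}b_i. \tag{5}$$

**Step 3: $\alpha^{[2]}=0$.** Put $R=[D_6,\Gamma]D_6^2\subset D_7$. Modulo $R$, the group $D_6$ is central, has exponent at most 2, and contains $[D_3,\Gamma]$. If $b$ represents $a$, it follows that
$$\delta:\Gamma\to D_6/R,\qquad \delta(g)=[b,g],$$
is a homomorphism. Both $\delta$ and the element $\tau=b^2R$ are independent of the representative $b$, and $\tau^2=1$.

The representative $[e_{j-3},x_j]$ is inverted by $x_j$, by (1). Hence $\delta(x_j)=\tau$ for all five $j$, and so
$$\delta(c)=\tau^5=\tau .$$
On the other hand, the representative $b_0=(e_0c)^2$ commutes with $e_0c$. Since $e_0\in N$, this gives
$$\delta(c)=\delta(e_0c)=1 .$$
Thus $\tau=1$ and $\delta$ is trivial.

It follows that $\alpha^{[2]}=0$. So $L_n=0$ unless $n=3$ or $n$ is a power of 2. In particular $D_6=D_8$ and $D_9=D_{16}$, whence $R\subset D_{16}$. We have proved
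$$b_i^2\in D_{16},\qquad [b_i,\Gamma]\subset D_{16}. \tag{6}$$

**Step 4: generators inverted by $c$.** Put $U=D_8$. It contains $P$, and its index in $\Gamma$ is at most $2^{5+5+1+5}=2^{16}$. By (5) and (6),
$$w_i:=[e_i,c]^2=(e_i^{-2}b_i)^2\equiv e_i^{-4}\pmod{D_{16}} .$$
By (1), $c$ inverts $w_i$. Now (Z2) gives
$$N=\langle e_0,\dots,e_4,b_0\rangle,\qquad U=\langle e_0^4,\dots,e_4^4\rangle=\langle w_0,\dots,w_4\rangle,\qquad D_{16}=U^2. \tag{7}$$

**Step 5: conclusion.** We claim that $Z=P^4[P,N]$ is trivial. Since $N$ is a pro-2 group, it suffices to prove this modulo $Z^2[Z,N]$. The hypotheses of the theorem pass to quotients. So we may assume that $Z$ is central in $N$ and has exponent at most 2.

Then $N$ has class at most 3 and $P$ is abelian. For $n,m\in N$,
$$[n^4,m]=[n,m]^4\,[[n,m],n]^6=[n,m]^4 .$$
Together with (7), this has the following consequences.

- $[U,N]\subset P^4$. In particular $[P,N]\subset P^4$, so $Z=P^4$.
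- $U^2$ is central in $N$, because $[U,N]\subset Z$.
- $U$ is abelian, because $[n^4,m^4]=[n,m^4]^4=1$.

Since $U$ is abelian and generated by the $w_i$, the element $c$ inverts all of $U$. In particular it inverts $P$.

The map $q:N\times N\to P$, $q(n,m)=[n,m]^2$, is multiplicative in each variable, because $[P,N]$ has exponent at most 2. By (6) and (7), both $b_i^2$ and $[b_i,m]$ are central in $N$. Hence
$$q(b_i,m)=[b_i^2,m]=1 .$$
Using (5), we obtain
$$q(e_i,e_j)^{-1}=q(e_i,e_j)^c=q(e_i^{-1}b_i,\ e_j^{-1}b_j)=q(e_i,e_j).$$
So $q^2$ is trivial on the generators of $N$ in (7), and hence identically. Thus $Z=P^4=1$, which proves the claim.

Since $Z=1$, the conclusions of this step hold in the original group. So $U$ is abelian and has five generators. Its subgroup $P$ is central in $N$ and has exponent dividing 4. Hence $|P|\le4^5$. ∎

## 4. Proof of Theorem A

### 4.1 Finiteness

Let $K$ be the imaginary field of Theorem A. By Lemma 1, the group $\Gamma=\mathrm{Gal}(K^\infty/\mathbb Q)$ satisfies the hypotheses of Theorem 2, with $c$ a complex conjugation. So $\Gamma$ has an open abelian subgroup. By part 4 of Lemma 1, that subgroup is finite. **Hence $K^\infty/K$ is finite.**

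The group $G=\mathrm{Gal}(K^\infty/K)$ satisfies $[G,G]\subset N$, and $N$ has class at most 2. So the tower has length at most 3.

Now consider the real field in part 3. Genus theory gives it 2-rank $6-2=4$. Complex conjugation is trivial in its Galois group $\Gamma$. By Lemma 1, the sixth inertia generator is therefore congruent to $x_0\cdots x_4$ modulo $N$. Since $N$ is the Frattini subgroup, $x_0,\dots,x_4$ generate $\Gamma$. The condition $(d/p_i)=1$ gives $y_i\equiv x_{i+1}x_{i+2}$. Theorem 2 applies with $c$ the sixth inertia generator, and part 3 follows as above.

### 4.2 The length is exactly 3

From now on $K$ is the imaginary field, and $H=\mathbb Q(\sqrt{d_0},\dots,\sqrt{d_4})$. We keep the notation of §3.

Rédei's theorem says that an imaginary quadratic field has 4-rank 0 exactly when the system
$$\sum_{j\in S_i}(z_i+z_j)=0\qquad\text{(for all } i)$$
has only constant solutions over $\mathbb F_2$. For $K$ the equations are $z_{i+1}=z_{i+2}$. So $\mathrm{Cl}_2(K)\cong(\mathbb Z/2)^4$ and $K^1=H$. It follows that
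$$\mathrm{Gal}(K^\infty/K^1)=N,\qquad \mathrm{Gal}(K^\infty/K^2)=P.$$

**Lemma 3.** *The $\varepsilon_i$ are linearly independent, and $\alpha\ne0$.*

*Proof.* Cohomology has coefficients $\mathbb F_2$ unless others are shown. We have $\dim H^1(G)=4$. Shafarevich's bound [Sh] gives
$$\dim H^2(G)\le\dim H^1(G)+\dim\mathcal O_K^\times/\mathcal O_K^{\times2}=5.$$
Since $[\Gamma:G]=2$, the Hochschild–Serre spectral sequence gives $\dim H^2(\Gamma)\le5+4+1=10$.

Put $V=\Gamma/N=L_1$, so that $H^*(V)=\mathbb F_2[z_0,\dots,z_4]$. The five-term sequence gives an exact sequence
$$0\to L_2^*\to H^2(V)\to H^2(\Gamma).$$
Here $\dim H^2(V)=15$ and $\dim L_2\le5$. So $\dim L_2=5$ and the last map is surjective. By this surjectivity, the differential
$$H^1(V,H^1(N))\to H^3(V) \tag{8}$$
in the spectral sequence for $N\subset\Gamma$ is injective.

We have $(\sum z_i\xi_i)^{[2]}=\sum f_i\varepsilon_i$, where $f_i=z_i(z_{i+1}+z_{i+2})$. So the $f_i$ form a basis of the image of $L_2^*$ in $H^2(V)$.

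Suppose $\alpha=0$. Then the $e_i$ generate $N$, so $H^1(N)=L_2^*$ is a trivial $V$-module. The map (8) is then the multiplication map $H^1(V)\otimes\langle f_0,\dots,f_4\rangle\to H^3(V)$. This map is not injective, because
$$\sum_i z_{i+3}f_i=0;$$
each monomial in the sum occurs twice. Hence $\alpha\ne0$. ∎

By Lemma 3 and (7), the space $\bar N=N/N^2$ has basis $e_0,\dots,e_4,b$, where $b$ is the common class of the $b_i$. By (5) and (6), $c$ fixes $b$ and sends $e_i$ to $e_i+b$. Thus
$$(c-1)(e_i\wedge e_j)=b\wedge(e_i+e_j),\qquad\text{so}\qquad \dim\,(c-1)\Lambda^2\bar N=4. \tag{9}$$

Suppose that $P=1$, so that $N$ is abelian. Put $F=K^\infty$ and consider the exact sequence
$$1\to\mathcal O_F^\times\to\mathcal U_F\to C_F\to \mathrm{Cl}(F)\to1,$$
where $\mathcal U_F$ is the group of unit idèles and $C_F$ is the idèle class group.

The $N$-module $\mathcal U_F$ is cohomologically trivial because $F/H$ is unramified. So is $\mathrm{Cl}(F)$, because it has odd order. Tate's theorem now gives
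$$\hat H^0(N,\mathcal O_F^\times)\cong\hat H^{-1}(N,C_F)\cong\hat H^{-3}(N,\mathbb Z)=\Lambda^2N .$$
These isomorphisms are $\Gamma$-equivariant, since the fundamental class of $F/H$ is the restriction of that of $F/\mathbb Q$. We obtain a $c$-equivariant surjection $\mathcal O_H^\times\to\Lambda^2\bar N$.

But $H$ is a CM field, so $(c-1)\mathcal O_H^\times$ consists of roots of unity and is cyclic. This contradicts (9). Hence $P\neq 1$, the length is exactly 3, and $2\le[K^3:K^2]\le2^{10}$.

### 4.3 The degree of $K^2/K^1$

We must compute the 2-part of the class number $h(H)$. Let $H^+$ be the maximal real subfield of $H$, and let $Q\in\{1,2\}$ be Hasse's unit index. Let $w(\cdot)$ denote the number of roots of unity. The analytic class number formula [Was, Theorem 4.17] gives
$$h(H)=h(H^+)\,Q\,w(H)\prod_{k}\frac{h(k)}{w(k)}, \tag{10}$$
where $k$ runs over the 16 imaginary quadratic subfields of $H$. We evaluate the 2-part of each factor.

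*Roots of unity.* No $d_j$ equals $-4$, since otherwise $j$ would lie in all four sets $S_i$ with $i\ne j$. So $w(H)$ and every $w(k)$ have 2-part 2.

*Quadratic class numbers.* The 16 fields $k$ contribute as follows.

- The five fields of prime discriminant have odd class number.
- The five fields of discriminant $d_id_{i+1}d_{i+3}$ have 4-rank 0 by Rédei's criterion, so each contributes 4.
- The five fields of discriminant $d_id_{i+1}d_{i+2}$ contribute the $h_i$.
- The field $K$ contributes 16.

*The unit index.* Let $p,p'$ be two odd primes among the $p_i$, and let $\epsilon$ be the fundamental unit of $\mathbb Q(\sqrt{pp'})$. It has norm 1, so $(1+\epsilon)^2/\epsilon$ is a positive integer. This integer generates the square of an ideal, so its squarefree part divides $pp'$.

Since $\epsilon$ is not a square, $\epsilon$ is $p$ times a square in $\mathbb Q(\sqrt{pp'})$. So $\eta=\sqrt{-\epsilon}$ is a unit of $H$ with $\eta/\bar\eta=-1$. As $\sqrt{-1}\notin H$, we get $Q=2$.

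*The real class number.* No $x_i$ lies in $\langle c\rangle N$, so $K^\infty/H^+$ is unramified at all finite primes. Also $K^\infty$ contains the Hilbert 2-class field of $H^+$. Let $C$ be the normal closure of $c$ in $\Gamma$. Then $\mathrm{Cl}_2(H^+)$ is the abelianization of $NC/C$.

In $L$ we have $[\xi_i,\sum_j\xi_j]=\varepsilon_{i-1}+\varepsilon_{i-2}$. By Lemma 3, $L_2(\Gamma/C)$ therefore has dimension exactly 1, and all the $\varepsilon_i$ coincide in it. Applying (3) and (4) to $\Gamma/C$ then gives $s_i=a=0$ there. Hence $L_n(\Gamma/C)=0$ for $n\ge3$, and $|NC/C|=2$.

Altogether, the 2-part of (10) is
$$2\cdot2\cdot2\cdot2^{-16}\cdot4^5\cdot16\cdot\prod_i h_i=2\prod_i h_i .$$
This completes the proof of Theorem A. ∎

## 5. Proof of Theorem B

### 5.1 The criterion

Let $\Gamma=\mathrm{Gal}(K^\infty/\mathbb Q)$, let $c$ be a complex conjugation, and suppose that $\Gamma$ is infinite. We construct a representation that contradicts (FM).

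**An open powerful subgroup.** By Lemma 1, $\mathfrak r$ maps onto the Lie subalgebra of $L$ generated by $L_1$, and $\gamma$ maps to the class of $c$. Choose a homogeneous basis of $[\mathfrak r,\mathfrak r]$, of degrees $n_1,\dots,n_m$, with all but at most one member in $[\mathfrak r,\gamma]$.

Lift the images of these basis vectors to elements $g_j\in D_{n_j}$. All but at most one of the $g_j$ can be chosen of the form $[g,c]$. By (1), these are inverted by $c$.

Let $n\ge\max n_j$, and let $k_j$ be the least integer with $2^{k_j}n_j\ge n$. By (Z1) and (Z2), the elements $g_j^{2^{k_j}}$ generate $D_n$, and their fourth powers generate $D_{4n}$.

At most $2m$ degrees $r\in[n,4n)$ have $L_r\ne0$. So $2m$ successive commutators with $\Gamma$ carry $D_n$ into $D_{4n}$. Hence $[D_n,\Gamma_{2m}]\subset D_{4n}$, where $\Gamma_r$ denotes the lower central series.

The subgroup $\Gamma_{2m}$ is open, because $\Gamma/[\Gamma,\Gamma]$ is finite. For large $n$ it therefore contains $D_n$, and then
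$$[D_n,D_n]\subset D_{4n}\subset D_n^4.$$
Thus $D_n$ is powerful. Its torsion elements form a finite normal subgroup, and the quotient is uniform [DDMS, Theorem 4.20].

Let $\mathfrak g\ne0$ be the $\mathbb Q_2$-Lie algebra of this uniform group. It is spanned by the logarithms of the generators $g_j^{2^{k_j}}$. So $c$ acts as $-1$ on a subspace of codimension at most 1. By part 4 of Lemma 1, $\mathfrak g=[\mathfrak g,\mathfrak g]$.

**Identifying $\mathfrak g$.** Write $\mathfrak g=\mathfrak g^+\oplus\mathfrak g^-$ for the eigenspaces of $c$. If $\mathfrak g^+=0$, then $\mathfrak g$ is abelian, which is impossible. So $\mathfrak g^+$ is spanned by a nonzero vector $h$.

For $u,v\in\mathfrak g^-$ write $[u,v]=\omega(u,v)h$. Since $\mathfrak g$ is perfect, $\omega\ne0$ and $\operatorname{ad}h$ is invertible on $\mathfrak g^-$. The Jacobi identity then gives
$$\omega(u,v)w+\omega(v,w)u+\omega(w,u)v=0\qquad(u,v,w\in\mathfrak g^-).$$
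Taking $\omega(u,v)\ne0$ shows that $\dim\mathfrak g^-=2$. So $\mathfrak g$ is perfect of dimension 3, and is therefore a form of $\mathfrak{sl}_2$.

**The Galois representation.** The action on $\mathfrak g$ gives a continuous homomorphism
$$G_{\mathbb Q}\to\Gamma\to \mathrm{PGL}_2(\overline{\mathbb Q}_2).$$
Its image has Lie algebra $\operatorname{ad}\mathfrak g$, so it is Zariski dense. The image of $c$ is nontrivial, and every inertia group has image of order at most 2.

By Tate's theorem $H^2(G_{\mathbb Q},\mathbb Q/\mathbb Z)=0$ [Se, Theorem 4]. So the obstruction to lifting to $\mathrm{SL}_2$ vanishes once the centre is enlarged to a finite group $\mu$ of roots of unity. We obtain a continuous lift
$$\rho:G_{\mathbb Q}\to\mu\cdot\mathrm{SL}_2(E),$$
with $E/\mathbb Q_2$ finite.

All inertia groups have finite image under $\rho$. The image of $\rho$ has a torsion-free open normal subgroup, so only finitely many primes ramify. The representation is absolutely irreducible and has infinite image. It is odd because $\rho(c)$ is a nonscalar involution. This contradicts (FM), and proves the criterion.

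### 5.2 Types II–V

Write $ij$ for $[\xi_i,\xi_j]$ and $ij|k$ for $[[\xi_i,\xi_j],\xi_k]$. Note that $ik|k=0$.

Bracket the five relations $\sum_{j\in S_i}ij=0$ with $\xi_k$ and solve. In each case, all the $ij|k$ are expressed through two elements $u_k,v_k\in\mathfrak r_3$. Each cell below contains two lists separated by a slash. The element $ij|k$ contains the summand $u_k$ exactly when $ij$ is in the first list, and $v_k$ exactly when $ij$ is in the second. Unlisted pairs give zero.

| $k$ | II | III | IV | V |
|---|---|---|---|---|
| 1 | 24,25,45 / 34 | 24,25,45 / 34 | 34,35,45 / 25 | 24,25,34,35 / 24,25,45 |
| 2 | 34 / 15 | 14,15,45 / 34 | 34,35,45 / 14,15,45 | 34,35,45 / 15 |
| 3 | 24,25,45 / 15 | 24,25,45 / 14,15,45 | 14,15,45 / 25 | 24,25,45 / 15 |
| 4 | 13,23,25,35 / 15 | 12,13,15,35 / 13,23,25,35 | 12,13 / 25 | 13,23,25,35 / 15 |
| 5 | 12,14,23,24 / 34 | 12,14,23,24 / 34 | 13,14,23,24 / 12,13 | 13,23,24,34 / 12,14,23 |

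The Jacobi identities $jk|i+ik|j+ij|k=0$ say that the following expressions vanish. The triple 123 gives no condition.

| $ijk$ | II | III | IV | V |
|---|---|---|---|---|
| 124 | $u_1$ | $u_1+u_2+u_4$ | $v_2+u_4$ | $u_1+v_1$ |
| 125 | $u_1+v_2+u_5$ | $u_1+u_2+u_5$ | $v_1+v_2+v_5$ | $u_1+v_1+v_2+v_5$ |
| 134 | $v_1+u_4$ | $v_1+v_3+u_4+v_4$ | $u_1+u_3+u_4$ | $u_1+u_4$ |
| 135 | $v_3$ | $v_3$ | $u_1+u_3+u_5+v_5$ | $u_1+v_3+u_5$ |
| 145 | $u_1+v_4+u_5$ | $u_1+u_4+u_5$ | $u_1+u_5$ | $v_1+v_4+v_5$ |
| 234 | $u_2+u_3+u_4$ | $v_2+u_3+v_4$ | $u_2$ | $u_2+u_3+u_4$ |
| 235 | $u_3+u_5$ | $u_3+u_5$ | $u_2+v_3+u_5$ | $u_2+u_3+u_5+v_5$ |
| 245 | $u_4+u_5$ | $u_2+v_4+u_5$ | $u_2+v_2+v_4+u_5$ | $u_2+u_4+u_5$ |
| 345 | $u_3+u_4+v_5$ | $u_3+v_3+u_4+v_4+v_5$ | $u_3$ | $u_3+u_4+u_5$ |

Put $\alpha=u_5$. Solving these equations shows that the elements listed below equal $\alpha$, and that the other $u_k,v_k$ vanish.

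- Type II: $v_1,v_2,u_3,u_4,v_4,u_5$.
- Type III: $v_1,u_2,v_2,u_3,u_4,u_5$.
- Type IV: $u_1,v_1,v_2,v_3,u_4,u_5$.
- Type V: $u_2,v_2,u_3,v_3,v_4,u_5,v_5$.

So $\alpha$ spans $\mathfrak r_3$. Except for $k=1$ in type V, $\alpha$ lies in the image of $\operatorname{ad}\xi_k$, and hence $[\alpha,\xi_k]=0$. In the exceptional case $\alpha=[34,\xi_2+\xi_4]$, and $\xi_1$ commutes with both $34$ and $\xi_2+\xi_4$. Therefore $\mathfrak r_4=0$ in all four types, and $\mathfrak r$ is finite-dimensional.

Modulo $[\mathfrak r_1,\gamma]$ we have the additional relations
$$12=13=23,\qquad 14+24+34=0,\qquad 15+25+35=0.$$
Put $\theta=24$ in types II, III and V, and $\theta=14$ in type IV. Together with the five defining relations, these give $12=0$ and make every $ij$ a multiple of $\theta$. So $\mathfrak r_2/[\mathfrak r_1,\gamma]$ has dimension at most 1.

Finally, the first table gives $[\theta,\gamma]=\alpha$ in each type. Hence $[\mathfrak r,\gamma]$ has codimension at most 1 in $[\mathfrak r,\mathfrak r]$. ∎

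## 6. Densities

Order the imaginary quadratic fields with five ramified primes by absolute discriminant. Those of even discriminant have relative density 0.

For odd discriminant, list the primes in increasing order. There are $2^4$ possible sign patterns for the $d_i$. For each, quadratic reciprocity allows $2^{10}$ systems of sets $S_i$. By Gerth [Ge], these $2^{14}$ possibilities are asymptotically equally frequent.

Type (I) has a cyclic symmetry group of order 5, so it accounts for $5!/5=24$ possibilities. Its density is $24/2^{14}=3/2048$.

Types II, III and IV are compatible with reciprocity and pairwise non-isomorphic, and they have no nontrivial symmetry. Each accounts for 120 possibilities. So types I–IV together have density $384/2^{14}=3/128$.
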